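\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand\Acal{\mathscr{A}}
\newcommand\Dcal{\mathscr{D}}
\newcommand\Ecal{\mathscr{E}}
\newcommand\Fcal{\mathscr{F}}
\newcommand\Ical{\mathscr{I}}
\newcommand\Pcal{\mathscr{P}}
\newcommand\Qcal{\mathscr{Q}}
\newcommand\Ucal{\mathscr{U}}
\newcommand\Rbb{\mathbb{R}}
\newcommand\tR{\mathsf{R}}
\newcommand\tW{\mathsf{W}}
\newcommand\tA{\mathsf{A}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\pred{\operatorname{pred}}
\newcommand\clw{\operatorname{cl}_\omega}
\newcommand\meet{\wedge}
\newcommand\MA{\mathrm{MA}}
\newcommand\PFA{\mathrm{PFA}}
\newcommand\BPFA{\mathrm{BPFA}}

\title[Linear orders of stationary sets]{A ten element basis for the linear orders of stationary sets}
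\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Aronszajn, basis, Baumgartner type, BPFA, Countryman, linear order, stationary set}
\subjclass[2020]{Primary: 03E35, 03E57, 06A05; Secondary: 03E02}

\begin{document}

\begin{abstract}
I will show that the Bounded Proper Forcing Axiom yields a complete local description of the linear orderings of $\omega_1$ modulo the nonstationary ideal. There are ten fixed orderings such that, given any other, some club is a diagonal union of sets on each of which the given ordering is equal to one of the ten. None of the ten can be omitted. This strengthens Moore's five element basis theorem, and the proof does not use that theorem. The conclusion is equiconsistent with an inaccessible cardinal.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove that, under the Bounded Proper Forcing Axiom ($\BPFA$), there are locally only ten ways to linearly order a stationary subset of $\omega_1$. Every linear ordering of a stationary set is \emph{equal}, on a stationary subset, to a member of a fixed list of ten.

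The starting point is the basis problem for uncountable linear orders. An uncountable linear order is \emph{Aronszajn} if it contains no copy of $\omega_1$, of its converse $\omega_1^*$, or of an uncountable set of reals. It is \emph{Countryman} if its square is a countable union of chains. Countryman orders are Aronszajn. Shelah constructed one in \cite{Sh} and conjectured that consistently every Aronszajn order contains one. Moore confirmed this using the Proper Forcing Axiom ($\PFA$). Together with work of Baumgartner \cite{B73} and of Abraham and Shelah \cite{AS}, this gave the following.

\begin{thm}\cite{M06} \label{five} ($\PFA$)
Let $X$ be a set of $\aleph_1$ reals and $C$ a Countryman order. Every uncountable linear order contains a copy of $X$, $\omega_1$, $\omega_1^*$, $C$, or $C^*$.
\end{thm}

The large cardinal needed for the consistency of this conclusion was reduced in \cite{KLMV}, and a more direct proof was given in \cite{VV}. Recently Krueger and Moore \cite{KM} proved that each instance of it can be forced by a proper forcing. Thus it follows from $\BPFA$ and is consistent relative to an inaccessible cardinal.

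Theorem \ref{five} locates one canonical suborder, possibly a very thin one, and says nothing about the rest of the order. One would like canonical suborders to cover almost all of it. For this, new orders have to be added to the list.

Fix distinct reals $r_\alpha$ $(\alpha<\omega_1)$. For each $\alpha<\omega_1$ fix a strictly increasing $\omega$-sequence $\eta_\alpha$ with supremum $\omega\cdot(1+\alpha)$. Consider the following orderings of $\omega_1$.
\begin{enumerate}
\item $<_1$ is the usual order.
\item $\alpha<_2\beta$ iff $r_\alpha<r_\beta$.
\item $\alpha<_3\beta$ iff $\eta_\alpha(n)<_1\eta_\beta(n)$ for the least $n$ at which the sequences differ.
\item $\alpha<_4\beta$ iff $\eta_\alpha(n)<_2\eta_\beta(n)$ for the least $n$ at which the sequences differ.
\item $<_5$ is a fixed Countryman ordering.
\end{enumerate}
Orders such as $<_3$ were introduced by Baumgartner \cite{B76}. These five orders and their converses will be called \emph{canonical}.

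\begin{defn}
A \emph{canonical decomposition} of a linear ordering $\prec$ of $\omega_1$ is a regressive function, defined on a club, on each fiber of which $\prec$ coincides with a canonical order.
\end{defn}

\begin{thm}\label{main} ($\BPFA$)
Every linear ordering of $\omega_1$ has a canonical decomposition. In particular, every linear ordering of a stationary subset of $\omega_1$ coincides with a canonical order on a stationary subset.
\end{thm}

The second assertion follows from the first by the pressing down lemma. No two canonical orders agree on a stationary set (Proposition \ref{distinct}), so ten is optimal. Theorem \ref{main} will be deduced from a theorem of ZFC, which also allows its exact strength to be computed.

\begin{thm}\label{virtual}
Every linear ordering of $\omega_1$ has a canonical decomposition in some proper forcing extension.
\end{thm}

\begin{thm}\label{strength}
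The assertion that every linear ordering of $\omega_1$ has a canonical decomposition is equiconsistent with the existence of an inaccessible cardinal.
\end{thm}

Neither the solution of Shelah's conjecture nor the main theorem of \cite{KM} is used, and the argument gives a new proof of the former. It makes no use of coherent trees or of the saturation of Aronszajn trees. The difficulty, as in \cite{M06}, is to choose colors at different countable elementary submodels so that the choices survive amalgamation. Here this is done by a compactness argument (Lemmas \ref{zP}--\ref{reflect}).

I should be clear about the scope of these results. They strengthen Theorem \ref{five}, but I do not know that they answer a previously posed question. They do not classify linear orders of size $\aleph_1$ up to embeddability, and the lower bound in Theorem \ref{strength} says nothing about the strength of Shelah's conjecture itself.

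\section{Background}

The reader is expected to be familiar with proper forcing and with elementary submodels as side conditions; see \cite{Ku}, \cite{PIF}, and \cite{T89}. The \emph{height} of a countable elementary submodel $M$ is $M\cap\omega_1$. The symbols $<$, $\leq$, and $\min$ always refer to the usual order on the ordinals.

Several ingredients are borrowed. Attaching to each model a point in the trace of a maximal filter of closed sets is a technique from the study of countably compact spaces under $\PFA$, due to Fremlin \cite{F} and Balogh \cite{Ba} and developed by Dow and Eisworth (see \cite{E}). The generic club is made closed as in Baumgartner's forcing with finite conditions \cite{B84}. The tree in Section \ref{red} is a version of the usual partition tree, and the type $\tW$ defined there is related to the capturing of points by models in \cite{IM}.

\section{The axioms}

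$\BPFA$ was introduced by Goldstern and Shelah \cite{GS}. I will use it in the form given by Bagaria \cite{Bag}.
\begin{description}
\item[$\BPFA$] Any $\Sigma_1$ statement with parameters in $H(\aleph_2)$ which is forced by a proper forcing is true.
\end{description}
The existence of a canonical decomposition is such a statement. Hence Theorem \ref{virtual} implies Theorem \ref{main}, and the next two sections take place in ZFC. We will need two known proper forcings.

\begin{thm}[Baumgartner {\cite[\S 7]{B84}}]\label{special}
If $T$ is a tree of height and cardinality at most $\omega_1$, then some proper forcing adds an $f:T\to\omega$ such that $\{t\geq_T s: f(t)=f(s)\}$ is a chain for every $s$ in $T$.
\end{thm}

The second forces an instance of Moore's principle Measuring.

\begin{thm}[Moore; see \cite{M05}, \cite{AK}]\label{measure}
If $F_\delta$ is a closed subset of $\delta$ for each $\delta<\omega_1$, then some proper forcing adds a club $E$ such that, for every limit point $\delta$ of $E$, a tail of $E\cap\delta$ is contained in or disjoint from $F_\delta$.
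\end{thm}

\section{A combinatorial reduction}\label{red}

In this section we attach to a linear ordering a local invariant with five values, and reduce Theorem \ref{virtual} to the comparison of two orderings with the same invariant.

First we check that the canonical orders are different. If $s$ is a finite sequence, put $[s]=\{\alpha: s\subseteq\eta_\alpha\}$. This set is convex in both $<_3$ and $<_4$.

\begin{lem}\label{ladder}
Let $M$ be a countable elementary submodel of $H(\aleph_2)$ of height $\delta$ containing the sequences used to define the canonical orders. Suppose that $S\subseteq\omega_1$ is in $M$ and $\delta\in S$.
\begin{enumerate}
\item For $i=3,4$ and every $n$, the set $S\cap[\eta_\delta\restriction n]\cap\delta$ has elements on both $<_i$-sides of $\delta$.
\item For some $s$, the set $S\cap[s{}^\frown\gamma]$ is uncountable for uncountably many $\gamma$.
\end{enumerate}
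\end{lem}

\begin{proof}
The sequence $\eta_\delta$ is cofinal in $\delta$, so its proper initial parts are in $M$. Since $\delta\notin M$, it is not an endpoint of $S\cap[\eta_\delta\restriction n]$. An element of this set on a given side of $\delta$ is on that side of all of $[\eta_\delta\restriction m]$ for some $m$. By elementarity there is such an element in $M$.

The tree of all $s$ with $S\cap[s]$ uncountable is in $M$ and contains every $\eta_\delta\restriction n$. It is therefore uncountable, which gives (2).
\end{proof}

\begin{prop}\label{distinct}
If $S$ is stationary, then $(S,<_3)$ contains a copy of $\omega_1$ and $(S,<_4)$ contains a copy of an uncountable set of reals. No two canonical orders agree on $S$.
\end{prop}

\begin{proof}
Lemma \ref{ladder} applies to $S$. Select one point from each of the uncountable sets in (2). The result is well ordered by $<_3$, and under $<_4$ it embeds into $\Rbb$. The same sets show that $(S,<_4)$ has uncountably many disjoint nondegenerate intervals, so it does not embed into $\Rbb$. By (1), $<_3$ and $<_1$ differ on $S$. These facts distinguish $<_3$, $<_4$, and their converses from each other and from the remaining six orders. Those six differ on every uncountable set.
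\end{proof}

Now let $\prec$ be any linear ordering of $\omega_1$.

\begin{defn}
Let $a\meet b$ be the least ordinal in the closed $\prec$-interval with endpoints $a$ and $b$. Write $\xi\sqsubseteq a$ if $\xi\meet a=\xi$, and put $\pred(a)=\{\xi:\xi\sqsubseteq a\}$. For $\nu\leq a$ put
$$I_\nu(a)=\{b: a\meet b\geq\nu\},\qquad a[\nu]=\min I_\nu(a).$$
\end{defn}

Thus $I_\nu(a)$ is the convex component of $a$ in $\omega_1\setminus\nu$. If $\nu\leq\xi\sqsubseteq a$, then $I_\nu(\xi)=I_\nu(a)$. It follows that $\sqsubseteq$ is a tree order contained in $\leq$ and that $a[\nu]=\min(\pred(a)\setminus\nu)$. A \emph{branch} is a downward closed $\sqsubseteq$-chain. Two branches with uncountable intersection are equal. The next proposition is immediate from the definitions.

\begin{prop}\label{tree}
\begin{enumerate}
\item If $\nu\leq a,b$, then $a\meet b\geq\nu$ iff $a[\nu]=b[\nu]$.
\item If $d<a\meet b$, then $d\meet a=d\meet b$, and $d\prec a$ iff $d\prec b$.
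\item Suppose that $\xi=a\meet b$ is less than $a$, $b$, and $d$. If $\xi\sqsubseteq d$ and $d$ is on the same side of $\xi$ as $a$, then $d\meet b=\xi$, and $d\prec b$ iff $a\prec b$.
\item If $B$ is a branch containing $a[\nu]$, then $a[\nu]=\min(B\setminus\nu)$.
\end{enumerate}
\end{prop}

A \emph{prepared order} is an ordering $\prec$ of $\omega_1$ together with an $f$ as in Theorem \ref{special} for the tree $(\omega_1,\sqsubseteq)$. Let $B_\xi$ be the branch generated by $\{a\sqsupseteq\xi:f(a)=f(\xi)\}$. Every uncountable branch is some $B_\xi$, since $f$ is constant on an uncountable part of it. Let $E_\prec$ be the club of limit ordinals $\nu$ such that for all $\xi,\zeta<\nu$:
\begin{itemize}
\item if $B_\xi$ is uncountable, then $B_\xi\cap\nu$ is cofinal in $\nu$;
\item if $B_\xi\cap B_\zeta$ is countable, then it is contained in $\nu$ (here $\xi=\zeta$ is allowed).
\end{itemize}

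\begin{defn}
For $\nu\leq a$ with $\nu$ in $E_\prec$, the \emph{type of $a$ at $\nu$} and the ordinal $o_\nu(a)$ are defined as follows.
\begin{description}
\item[$\tR$] $\pred(a)\cap\nu$ is bounded in $\nu$. Then $o_\nu(a)$ is the least ordinal which includes this set.
\item[$\tW$] $a[\nu]$ is in $B_\xi$ for some $\xi<\nu$. Then $o_\nu(a)=\xi+1$ for the least such $\xi$.
\item[$\tA$] Neither of these holds. Then $o_\nu(a)=\nu$.
\end{description}
\end{defn}

In type $\tW$ the branch $B_\xi$ is uncountable and cofinal in $\nu$, so the types are exclusive. Notice that $o_\nu(a)<\nu$ exactly when the type is not $\tA$.

\begin{lem}\label{persist}
Suppose that $\gamma\leq a$ and $\gamma\in E_\prec$.
\begin{enumerate}
\item If $\nu\in E_\prec$ and $o_\gamma(a)<\nu\leq\gamma$, then $a$ has the same type at $\nu$ as at $\gamma$, and $o_\nu(a)=o_\gamma(a)$.
\item If $\gamma$ is a limit point of $E_\prec$ and $a$ has type $\tA$ at $\gamma$, then $o_\nu(a)$ converges to $\gamma$ as $\nu\in E_\prec$ increases to $\gamma$.
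\end{enumerate}
\end{lem}

\begin{proof}
For type $\tR$, (1) is clear. For type $\tW$ with $o_\gamma(a)=\xi+1$, we have $a[\nu]\sqsubseteq a[\gamma]\in B_\xi$. If $a[\nu]$ is also in $B_\zeta$ with $\zeta<\nu$, then $B_\zeta=B_\xi$ by the definition of $E_\prec$. This proves (1).

Suppose that (2) fails. Then for some $\beta<\gamma$ there are cofinally many $\nu\in E_\prec\cap\gamma$ with $o_\nu(a)\leq\beta<\nu$. If $a$ has type $\tR$ at cofinally many of them, then it has type $\tR$ at $\gamma$. Otherwise, by (1), there is a single uncountable $B_\xi$ with $\xi<\beta$ which contains $a[\nu]$ for cofinally many $\nu$. Take $b\in B_\xi\setminus\gamma$. For these $\nu$ we have $a[\nu]=b[\nu]$, and so $a\meet b\geq\gamma$. Hence $a[\gamma]=b[\gamma]\in B_\xi$ and $a$ has type $\tW$ at $\gamma$. Both cases contradict the hypothesis.
\end{proof}

\begin{defn}
Let $E\subseteq E_\prec$ be a club and let $\gamma\leq a$ be a limit point of $E$. We say that $a$ has \emph{kind $(t,t')$ at $\gamma$} (relative to $E$) if it has type $t$ at $\gamma$ and type $t'$ at all sufficiently large $\nu\in E\cap\gamma$.
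\end{defn}

A kind need not exist. By Lemma \ref{persist}(1) the only possibilities are
$$k_1=(\tW,\tW),\quad k_2=(\tR,\tR),\quad k_3=(\tA,\tW),\quad k_4=(\tA,\tR),\quad k_5=(\tA,\tA).$$
Types and kinds are unchanged in extensions which preserve $\omega_1$.

\begin{lem}\label{kinds}
Let $1\leq i\leq5$ and suppose that $<_i$ is prepared. There is a club $E\subseteq E_{<_i}$ such that for all $\nu<\delta$ in $E$, the types of $\delta$ at $\delta$ and at $\nu$ form the pair $k_i$.
\end{lem}

\begin{proof}
Take a continuous $\in$-chain of countable elementary submodels of $H(\aleph_2)$ containing all of the data. Let $E$ be the set of their heights and let $M_\nu$ be the model of height $\nu$. We use three observations about $\nu\leq a$ with $\nu\in E$. The type is $\tR$ iff $I_\beta(a)\cap\nu$ is empty for some $\beta<\nu$. If $a[\nu]$ lies on an uncountable branch which belongs to $M_\nu$, then the type is $\tW$. If the type is $\tW$, then $I_\nu(a)$ is uncountable.

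For $<_1$, the whole of $\omega_1$ is a branch and the type is always $\tW$.

For $<_2$, choose $\beta<\nu$ such that $\{r_\alpha:\alpha<\beta\}$ is dense in $\{r_\alpha:\alpha<\omega_1\}$. Then $I_\beta(a)$ has at most two elements. If it met $\nu$, it would be contained in $M_\nu$. So the type is always $\tR$.

For $<_5$, a set which selects one point from each $I_\beta(a)$, with $\beta$ fixed, embeds into $\Rbb$ and is therefore countable. So for $\beta<\nu$ all of these components meet $\nu$, and the type is not $\tR$. If $\xi$ is on a branch, then all later elements of the branch are on one side of $\xi$. An uncountable branch would thus contain a copy of $\omega_1$ or $\omega_1^*$. Hence the type is always $\tA$.

Now let $i$ be $3$ or $4$. By Lemma \ref{ladder}(1), every $b\ne\delta$ is separated from $\delta$ by an ordinal less than $\delta$. So $I_\delta(\delta)=\{\delta\}$. If $\beta<\delta$, then for large $n$ the convex set $[\eta_\delta\restriction n]$ is disjoint from $\beta$, and hence $I_\beta(\delta)$ meets $\delta$. Thus $\delta$ has type $\tA$ at $\delta$.

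Given $\nu\in E\cap\delta$, let $n$ be least such that $\gamma=\eta_\delta(n)\geq\nu$, and put $s=\eta_\delta\restriction n$. The set $G=\{\eta_\alpha(n):\alpha\in[s]\}$ is in $M_\nu$ and contains $\gamma$, so it is uncountable.

If $i=3$, the sets
$$J_\beta=\{\alpha\in[s]:\eta_\alpha(n)\geq\omega\cdot(1+\beta)\}\qquad(\beta<\omega_1)$$
are nonempty, convex, and decreasing, and $J_\beta$ is disjoint from $\beta$. Let $b_\beta$ be the common value of $\alpha[\beta]$ for $\alpha\in J_\beta$. These points generate an uncountable branch which is in $M_\nu$. Since $\delta\in J_\nu$, we have $\delta[\nu]=b_\nu$ and the type at $\nu$ is $\tW$.

If $i=4$, choose $\beta<\nu$ such that $\{r_{\eta_\alpha(n)}:\alpha\in[s]\cap\beta\}$ is dense in $\{r_\xi:\xi\in G\}$. As $\gamma\notin M_\nu$, the real $r_\gamma$ is a limit of the latter set from both sides. Therefore $I_\beta(\delta)\subseteq[s{}^\frown\gamma]$. This set is disjoint from $\nu$, so the type at $\nu$ is $\tR$.
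\end{proof}

The following will be proved in the next section.

\begin{thm}\label{compare}
Let $\prec_0$ and $\prec_1$ be prepared orders and let $E\subseteq E_{\prec_0}\cap E_{\prec_1}$ be a club. Let $S$ be the set of limit points $\delta$ of $E$ such that $\delta$ has a kind at $\delta$ in both orders and the two kinds are equal. Then some proper forcing adds a club $D$ and a regressive function on $S\cap D$, on each fiber of which $\prec_0$ and $\prec_1$ are equal or converse.
\end{thm}

\begin{proof}[Proof of Theorem \ref{virtual} from Theorem \ref{compare}]
Use Theorem \ref{special} to prepare $\prec$ and the five orders $<_i$. The order $<_5$ remains Countryman in all of our extensions. By Lemma \ref{persist}(1), the set of $\nu\in E_\prec\cap\delta$ at which $\delta$ does not have type $\tR$ is closed in $\delta$. The same is true for $\tW$. Two applications of Theorem \ref{measure} therefore give a club $E\subseteq E_\prec$ such that each limit point $\delta$ of $E$ has a $\prec$-kind at $\delta$. Shrink $E$ so that it lies within the five clubs given by Lemma \ref{kinds}.

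The limit points of $E$ are now divided into sets $S_1,\ldots,S_5$ according to their $\prec$-kind. Apply Theorem \ref{compare} to $\prec$ and $<_i$ for each $i$ in turn, obtaining clubs $D_i$ and regressive functions $g_i$ on $S_i\cap D_i$. For $\delta\in S_i$ which is in all five clubs, put $g(\delta)=5\cdot g_i(\delta)+(i-1)$. This is a canonical decomposition of $\prec$, and it was added by a finite iteration of proper forcings.
\end{proof}

\section{The proof of the main result}

Fix $\prec_0$, $\prec_1$, $E$, and $S$ as in Theorem \ref{compare}. An index $j<2$ will indicate which of the two prepared orders a piece of notation refers to. For $a\ne b$, put $c(a,b)=1$ if the orders agree on $\{a,b\}$ and $c(a,b)=-1$ otherwise.

Let $K$ be the compact space $\{-1,1\}^{\omega_1}$. Fix regular cardinals $\lambda<\kappa<\theta$ such that
$$\Pcal(\Pcal(K))\in H(\lambda),\qquad \Pcal(H(\lambda))\in H(\kappa),\qquad \Pcal(H(\kappa))\in H(\theta).$$
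A \emph{small model} is a countable elementary submodel of $H(\lambda)$ containing the two orders. Our first task is to give each small model $P$ a point $z_P\in K$ which predicts the color between an ordinal outside of $P$ and a copy of it inside $P$.

\begin{lem}\label{side}
If $P$ is a small model, $\Ucal\in P$ is an ultrafilter on $\omega_1$, and $a\in\omega_1\setminus P$, then $c(\cdot,a)$ is constant on $H\cap P$ for some $H\in\Ucal\cap P$.
\end{lem}

\begin{proof}
It is enough to find, for a single order $\prec$ in $P$, an $H\in\Ucal\cap P$ such that $H\cap P$ lies on one side of $a$. We may assume that $\Ucal$ is nonprincipal. After reversing $\prec$ if necessary, the set
$$L=\{\xi:\{\zeta:\xi\prec\zeta\}\in\Ucal\}$$
is in $\Ucal$. If all elements of $L\cap P$ precede $a$, take $H=L$. Otherwise $a\prec\xi$ for some $\xi\in L\cap P$, and we take $H=\{\zeta:\xi\prec\zeta\}$.
\end{proof}

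\begin{lem}\label{zP}
For each small model $P$ there is a $z_P\in K$ with the following property. Suppose that $\Ical\in P$ is an ideal on $\omega_1^k$ and that $\bar a\in(\omega_1\setminus P)^k$ belongs to no member of $\Ical\cap P$. Then there is an $H\subseteq\omega_1^k$ in $P\setminus\Ical$ such that $c(b_i,a_i)=z_P(a_i)$ for all $\bar b\in H\cap P$ and $i<k$.
\end{lem}

\begin{proof}
Each pair $(\Ical,\bar a)$ imposes a clopen requirement on $z_P$, so it suffices to satisfy finitely many pairs $(\Ical_m,\bar a^m)$. Let $\bar e\in\omega_1^n$ list all of their entries without repetition. Let $\pi_m$ be the coordinate map with $\pi_m(\bar e)=\bar a^m$.

No finite collection of sets $\pi_m^{-1}(I)$ with $I\in\Ical_m$ covers $\omega_1^n$. Otherwise there would be such a collection in $P$, and it would cover $\bar e$. Hence $P$ contains an ultrafilter $\Ucal$ on $\omega_1^n$ to which none of these sets belongs. Applying Lemma \ref{side} to the projections of $\Ucal$, find $H\in\Ucal\cap P$ such that each $c(b_i,e_i)$ is constant for $\bar b\in H\cap P$. Let $z(e_i)$ be the constant value. The set $\pi_m[H]$ is not in $\Ical_m$, and each of its elements in $P$ is the image of an element of $H\cap P$. So $z$ meets the requirements.
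\end{proof}

Fix the assignment $P\mapsto z_P$. For $Y\subseteq K$, let $\clw Y$ be the union of the closures of the countable subsets of $Y$. Call $Y$ \emph{$\omega$-closed} if $Y=\clw Y$; every set of the form $\clw Y$ is $\omega$-closed. The sets
$$\clw\{z_P:P\in\Ecal\},$$
where $\Ecal$ is a club of small models, have the finite intersection property. Extend them to a maximal family $\Fcal$ of $\omega$-closed sets with this property.

A subset $Y$ of $K$ is \emph{positive} if it meets every member of $\Fcal$. In that case $\clw Y\in\Fcal$ by maximality. Recursively, $Y\subseteq K^{k+1}$ is positive if the set of $x$ such that $Y_x=\{\bar y:x{}^\frown\bar y\in Y\}$ is positive is itself positive. For each $k$, the subsets of $K^k$ which are not positive form an ideal.

If $N$ is a countable elementary submodel of $H(\lambda)$, $H(\kappa)$, or $H(\theta)$ containing $\Fcal$, put
$$\Tr(N)=\bigcap\{\overline{F\cap N}:F\in\Fcal\cap N\}.$$
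This is a nonempty compact set which depends only on $N\cap H(\lambda)$. It is contained in every $F\in\Fcal\cap N$. By compactness, any open set containing it contains $\overline{F\cap N}$ for some $F\in\Fcal\cap N$.

\begin{lem}\label{trace}
Let $N,N_0,\ldots,N_{k-1}$ be models as above.
\begin{enumerate}
\item If $Y\in N$ and $\clw Y\in\Fcal$, then $\Tr(N)\subseteq\overline{Y\cap N}$.
\item If $Y\in N$ is a positive subset of $K^k$ and $O$ is an open set meeting $\Tr(N)$, then $Y\cap N\cap O^k$ is nonempty.
\item Suppose that $x_i\in\Tr(N_i)$ for $i<k$, and that $N_i,x_i\in N_{i+1}$ for $i<k-1$. Then every $Y\subseteq K^k$ in $N_0$ which contains $\bar x$ is positive.
\end{enumerate}
\end{lem}

\begin{proof}
A point of $N\cap\clw Y$ is in the closure of a countable subset of $Y$ which is an element, and hence a subset, of $N$. This gives (1). For (2), use (1) to choose the coordinates one at a time.

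For (3) with $k=1$, a set in $N_0$ which is not positive is disjoint from some $F\in\Fcal\cap N_0$, and so omits $x_0$. For larger $k$, the section $Y_{x_0}\in N_1$ is positive by induction. Now apply the case $k=1$ to the set of $x$ with $Y_x$ positive.
\end{proof}

A \emph{large model} is a countable elementary submodel of $H(\theta)$ which contains the prepared orders, $E$, $\lambda$, $\kappa$, $\Fcal$, and the map $P\mapsto z_P$.

\begin{defn}
If $M$ is a large model, then $x\in\Tr(M)$ is \emph{robust for $M$} if for every neighborhood $O$ of $x$ and every $e\in M\cap H(\lambda)$, there is a small model $P\in M$ containing $e$ and $\Fcal$ such that
$$z_P\in O\qquad\text{and}\qquad\Tr(P)\cap O\ne\emptyset.$$
\end{defn}

The point of the definition is that both requirements are met by the same $P$. The next lemma is the heart of the argument.

\begin{lem}\label{robust}
Every large model $M$ has a robust point.
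\end{lem}

\begin{proof}
Suppose not. By compactness there are open sets $O_i$ $(i<m)$ covering $\Tr(M)$ and a single $e\in M\cap H(\lambda)$ such that, for every small $P\in M$ containing $e$ and $\Fcal$,
\begin{equation}\label{bad}
z_P\in O_i\quad\text{implies}\quad\Tr(P)\cap O_i=\emptyset.
\end{equation}
For $J\subseteq m$ put $O(J)=\bigcup_{i\in J}O_i$. Call $J$ \emph{sufficient} if every club of small models which belongs to $M$ has an element $P\in M$ such that $\Fcal\in P$ and $\Tr(P)\subseteq O(J)$. There is an $F\in\Fcal\cap M$ with $\overline{F\cap M}\subseteq O(m)$, and considering models which contain $F$ shows that $m$ is sufficient. Let $J$ be a minimal sufficient set. It is nonempty.

For $i\in J$, let $\Ecal_i\in M$ witness that $J\setminus\{i\}$ is not sufficient. Let $\Ecal\in M$ be the club of those $P\in\bigcap_{i\in J}\Ecal_i$ which contain $e$ and $\Fcal$. Consider the countable elementary submodels $Q$ of $H(\kappa)$ which contain $\Ecal$, $\Fcal$, and $P\mapsto z_P$. Their intersections with $H(\lambda)$ include a club of small models which belongs to $M$. Since $J$ is sufficient, there is such a $Q$ in $M$ with $\Tr(Q)\subseteq O(J)$. Pick $F\in\Fcal\cap Q$ with $\overline{F\cap Q}\subseteq O(J)$.

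The set $Y=\{z_P:F\in P\in\Ecal\}$ is in $Q$, and $\clw Y\in\Fcal$ by the choice of $\Fcal$. By Lemma \ref{trace}(1) and elementarity, there is a $P\in\Ecal\cap Q$ containing $F$ such that $z_P\in O_i$ for some $i\in J$. We have
$$\Tr(P)\subseteq\overline{F\cap P}\subseteq\overline{F\cap Q}\subseteq O(J).$$
By (\ref{bad}), $\Tr(P)\subseteq O(J\setminus\{i\})$. As $P\in\Ecal_i\cap M$, this contradicts the choice of $\Ecal_i$.
\end{proof}

\begin{lem}\label{reflect}
Let $N_i$ $(i<k)$ be large models with heights $\delta_i$ and robust points $x_i$, such that $N_i,x_i\in N_{i+1}$ for $i<k-1$. Suppose that $Z\subseteq\omega_1^k\times K^k$ is in $N_0$ and contains $(\bar\delta,\bar x)$. Then there are arbitrarily large $\mu\in E\cap\delta_0$ with the following property. For every $\beta<\mu$ there is a $(\bar\nu,\bar y)\in Z\cap N_0$ such that for all $i,m<k$
$$\beta<\nu_i<\mu,\qquad c(\nu_i,\delta_i)=x_0(\delta_i),\qquad y_i(\delta_m)=x_0(\delta_m).$$
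\end{lem}

\begin{proof}
Let $O$ be the set of points which agree with $x_0$ at every $\delta_m$. Use robustness to find a small $P\in N_0$, containing $\Fcal$, $Z$, $E$, and any prescribed ordinal below $\delta_0$, such that $z_P\in O$ and $O$ meets $\Tr(P)$. Let $\mu$ be the height of $P$.

Given $\beta<\mu$, define for $H\subseteq\omega_1^k$
$$Y(H)=\{\bar y:\exists\bar\nu\in H\ ((\bar\nu,\bar y)\in Z\text{ and }\min\bar\nu>\beta)\}.$$
The sets $H$ for which $Y(H)$ is not positive form an ideal $\Ical\in P$. If $\bar\delta\in H\in P$, then $\bar x\in Y(H)\in N_0$, and so $H\notin\Ical$ by Lemma \ref{trace}(3). Lemma \ref{zP} now gives an $H\in P$ such that $Y(H)$ is positive and
$$c(\nu_i,\delta_i)=z_P(\delta_i)=x_0(\delta_i)$$
for all $\bar\nu\in H\cap P$ and $i<k$. By Lemma \ref{trace}(2) there is a $\bar y\in Y(H)\cap P\cap O^k$. Take $\bar\nu\in H\cap P$ witnessing that $\bar y\in Y(H)$.
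\end{proof}

We can now define the forcing.

\begin{defn}\label{forcing}
A condition $p$ in $\Qcal$ consists of a finite set $D_p\subseteq\omega_1$ of \emph{marks} and, for each $\delta\in D_p$, the following data: a large model $N_\delta$ of height $\delta$, a point $x_\delta$ robust for $N_\delta$, a countable ordinal $u_\delta\geq\delta$, and a \emph{label} $\ell_\delta<\delta$. The \emph{sign} of $\delta$ is $\epsilon_\delta=x_\delta(\delta)$. Two marks are \emph{linked} if they are in $S$ and have the same label and sign. We require:
\begin{enumerate}
\item If $\nu<\gamma$ are marks, then $N_\nu$, $x_\nu$, and $u_\nu$ are in $N_\gamma$.
\item If $a\in S$ and $\gamma$ are marks with $\ell_a<\gamma\leq a$, then
\begin{enumerate}
\item $x_\gamma(a)=\epsilon_a$;
\item $a$ has a kind at $\gamma$ in both orders, and these are equal;
\item for each mark $\nu$ with $\ell_a<\nu<\gamma$, the ordinals $o^0_\gamma(a)$ and $o^1_\gamma(a)$ are both less than, both equal to, or both greater than $\nu$.
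\end{enumerate}
\item If $a<b$ are linked, then
\begin{enumerate}
\item $c(a,b)=\epsilon_a$;
\item for each mark $\nu$ with $\ell_a<\nu\leq a$, we have $a\meet_0b\geq\nu$ iff $a\meet_1b\geq\nu$.
\end{enumerate}
\end{enumerate}
An extension may add marks and increase the ordinals $u_\delta$. It keeps the other data.
\end{defn}

Every mark is a limit point of $E$, since large models contain $E$.

\begin{lem}\label{proper}
$\Qcal$ is proper.
\end{lem}

\begin{proof}
Let $M^*$ be a countable elementary submodel of a sufficiently large $H(\chi)$ containing everything defined so far. Put $M=M^*\cap H(\theta)$ and let $\delta$ be its height. Any condition in $M^*$ can be extended by adding the mark $\delta$ with $N_\delta=M$, a robust $x_\delta$, $u_\delta=\delta$, and a label above all of the old marks. Indeed, $\delta$ is linked to no other mark, and (2b) holds by the definition of $S$.

It remains to show that if $\Dcal\in M^*$ is a subset of $\Qcal$ and $p\in\Dcal$ has $N_\delta=M$, then $p$ is compatible with an element of $\Dcal\cap M^*$. Call the marks of $p$ below $\delta$ \emph{low}, and call the others, $\delta=\delta_0<\cdots<\delta_{k-1}$, \emph{high}. The restriction $p_0$ of $p$ to its low marks is in $M$. A high mark $a$ is \emph{active} if $a\in S$ and $\ell_a<\delta$. By (2b), we may speak of the type and kind of an active mark at $\delta$ without specifying the order.

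Consider conditions $q\in\Dcal$ which consist of $p_0$ followed by $k$ further marks $\nu_0<\cdots<\nu_{k-1}$. If $a=\delta_i$, write $a'$ for $\nu_i$. Let $\Acal$ be the set of those $q$ which satisfy the following for all high $a,b$ and $j<2$.
\begin{enumerate}
\item[(i)] $\epsilon_{a'}=\epsilon_a$, and $a'\in S$ iff $a\in S$. If $\ell_a<\delta$, then $\ell_{a'}=\ell_a$; otherwise $\ell_{a'}\geq\nu_0$.
\item[(ii)] If $\nu$ is low and $a[\nu]_j<\delta$, then $a'[\nu]_j=a[\nu]_j$.
\item[(iii)] If $\xi=a\meet_jb<\delta$, then $\xi\sqsubset_ja'$ and $a'$ is on the same $\prec_j$-side of $\xi$ as $a$.
\item[(iv)] $f_j(a'[\nu_0]_j)=f_j(a[\delta]_j)$.
\item[(v)] If $a$ has $\prec_j$-type $\tW$ at $\delta$ with $o^j_\delta(a)=\xi+1$, then for every high $\gamma\leq a$ we have $a'[\gamma']_j\in B^j_\xi$ iff $a[\gamma]_j\in B^j_\xi$.
\end{enumerate}
These requirements involve only finitely many parameters, all from $M^*$. Thus $\Acal\in M^*$, and $p\in\Acal$.

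Choose $\alpha<\delta$ above each ordinal less than $\delta$ which is a mark or label of $p$, or has the form $o^j_\gamma(a)$ or $a\meet_jb$ for marks $a,b,\gamma$ of $p$. By (2b) and Lemma \ref{persist}(2), we may also arrange that for every active $a$ and $j<2$:
\begin{itemize}
\item the $\prec_j$-type of $a$ is constant on $E\cap(\alpha,\delta)$;
\item if $a$ has type $\tA$ at $\delta$, then $o^j_\nu(a)$ is above all low marks for every $\nu\in E\cap(\alpha,\delta)$.
\end{itemize}
Let $Z\in M$ be the set of pairs $(\bar\nu,\langle x_{\nu_i}:i<k\rangle)$ arising from members of $\Acal$. Apply Lemma \ref{reflect} to $Z$ and the high part of $p$ to get $\mu>\alpha$. Choose $\beta\in(\alpha,\mu)$ above each $o^j_\mu(a)$ which is less than $\mu$, for $a$ active and $j<2$. By Lemma \ref{reflect} and elementarity, there is a $q\in\Acal\cap M^*$ whose \emph{new} marks $\nu_i$ lie in $(\beta,\mu)$ and satisfy, for all high $a$,
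\begin{equation}\label{colors}
c(a',a)=x_\delta(a),\qquad x_{\nu_i}(a)=x_\delta(a).
\end{equation}
I will show that $q\cup p$ is a condition. Item (1) of Definition \ref{forcing} holds because $q\in M$.

\begin{claim}
$q\cup p$ satisfies item (2).
\end{claim}

\begin{proof}
The instances which are not already instances for $p$ or $q$ have $a$ active and at least one of $\nu,\gamma$ new. Let $(t,t')$ be the kind of $a$ at $\delta$. If $\gamma$ is new, then (2a) follows from (\ref{colors}). Also $a$ has kind $(t',t')$ at $\gamma$ in both orders, which gives (2b).

For (2c), first suppose that $\gamma$ is high and $\nu$ is new. Each $o^j_\gamma(a)$ is either less than $\alpha$ or at least $\delta$. Which of these happens does not depend on $j$, by (2c) for $p$ if $\gamma>\delta$ and by (2b) for $p$ if $\gamma=\delta$.

Now suppose that $\gamma$ is new. If $t\ne\tA$, then $o^j_\gamma(a)=o^j_\delta(a)<\alpha$ by Lemma \ref{persist}(1). This settles the case of new $\nu$, and for low $\nu$ we use (2c) for $p$. If $t=\tA$ and $t'\ne\tA$, then $o^j_\gamma(a)=o^j_\mu(a)$, which is above all low marks and below all new ones. If $t=t'=\tA$, then $o^j_\gamma(a)=\gamma$ for both $j$.
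\end{proof}

\begin{claim}
$q\cup p$ satisfies item (3).
\end{claim}

\begin{proof}
For two marks of $q$ there is nothing to check. For two marks $a,b$ of $p$, the only additional instances are those of (3b) in which $a$ and $b$ are active and $\nu$ is new. Here $a\meet_jb\geq\nu$ iff $a\meet_jb\geq\delta$, so (3b) for $p$ applies.

The remaining linked pairs have the form $a',b$ with $a$ and $b$ high. Then $\ell_{a'}=\ell_b<\alpha$. By (i), $a$ and $b$ are active and are linked or equal. Hence $a\meet_jb$ is less than $\delta$ for both $j$ or for neither.

Suppose that it is less than $\delta$ for both. By (iii) and Proposition \ref{tree}(3), $c(a',b)=c(a,b)$ and $a'\meet_jb=a\meet_jb<\alpha$. Both parts of (3) follow from (3) for $p$.

Otherwise Proposition \ref{tree}(2) gives $c(a',b)=c(a',a)$ and $a'\meet_jb=a'\meet_ja$. By (\ref{colors}), $c(a',a)=x_\delta(a)=\epsilon_a$, which is (3a). For (3b) we must check that if $\nu$ is a mark with $\ell_a<\nu\leq a'$, then the truth of
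\begin{equation}\label{same}
a'[\nu]_j=a[\nu]_j
\end{equation}
does not depend on $j$.

If $\nu$ is low, then by (ii) equation (\ref{same}) fails iff $a[\nu]_j\geq\delta$. This happens iff $a$ has type $\tR$ at $\delta$ and $o^j_\delta(a)\leq\nu$. By (2c) for $p$, this does not depend on $j$.

Now let $\nu=\gamma'$, where $\gamma\leq a$ is high. If (\ref{same}) holds, then $\zeta=a'[\nu_0]_j=a[\nu_0]_j$ is less than $\delta$ and satisfies $\zeta\sqsubseteq_ja[\delta]_j$. By (iv), $a[\delta]_j\in B^j_\zeta$. So unless $a$ has type $\tW$ at $\delta$, equation (\ref{same}) fails for both $j$.

Finally suppose that $a$ has type $\tW$ at $\delta$, and put $B=B^j_\xi$ where $o^j_\delta(a)=\xi+1$. Then $a[\nu]_j\in B$. By Proposition \ref{tree}(4), equation (\ref{same}) holds iff $a'[\gamma']_j\in B$. By (v) this holds iff $a[\gamma]_j\in B$, which by Lemma \ref{persist}(1) is equivalent to $o^j_\gamma(a)<\delta$. This is true for both $j$ if $\gamma=\delta$, and is independent of $j$ by (2c) for $p$ if $\gamma>\delta$.
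\end{proof}

Thus $q\cup p$ is a common extension of $p$ and of $q\in\Dcal\cap M^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Let $D$ be the set of marks of conditions in a generic filter for $\Qcal$. It is unbounded by the first paragraph of the proof of Lemma \ref{proper}. Suppose that $\gamma$ is not a mark of $p$ and that $\nu$ is the largest mark of $p$ below $\gamma$. Replacing $u_\nu$ with $\max(u_\nu,\gamma)$ gives an extension which forces that $D$ is disjoint from $(\nu,\gamma]$. Hence $D$ is closed.

For $\delta\in S\cap D$, let $g(\delta)$ be $2\cdot\ell_\delta$ or $2\cdot\ell_\delta+1$ according to the sign of $\delta$. This function is regressive, and any two points of a fiber are linked. By (3a), $c$ is constant on each fiber.
\end{proof}

This completes the proofs of Theorems \ref{virtual} and \ref{main}.

\section{Closing remarks}

We begin with the consistency strength.

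\begin{proof}[Proof of Theorem \ref{strength}]
Let $\kappa$ be inaccessible and fix the canonical orders. Iterate the forcings of Theorem \ref{virtual} with countable support for $\kappa$ steps. Applying that theorem inside the current $V_\kappa$, we may take each iterand to have size less than $\kappa$. The iteration is proper and $\kappa$-c.c., and every ordering of $\omega_1$ in the extension appears at an intermediate stage (see \cite{PIF}). The usual bookkeeping gives each of them a canonical decomposition, which persists.

Conversely, assume that every ordering has a canonical decomposition. I will show that there are no Kurepa trees. By a theorem of Solovay (see \cite{Ku}), $\aleph_2$ is then inaccessible in $L$.

Let $T\subseteq2^{<\omega_1}$ be a downward closed tree whose $\alpha$th level is $\{t^n_\alpha:n<\omega\}$. Order $T$ lexicographically, with each sequence preceding its extensions. Put $\alpha\prec_n\beta$ iff $t^n_\alpha$ precedes $t^n_\beta$, and fix a canonical decomposition of each $\prec_n$. If $b\in2^{\omega_1}$ is a cofinal branch of $T$, then by pressing down there are an $n$ and a fiber $H$ of the $n$th decomposition such that $\{\alpha\in H:t^n_\alpha\subseteq b\}$ is stationary. On this set $\prec_n$ is the usual order. By Proposition \ref{distinct}, it is the usual order on all of $H$.

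Two branches cannot share the pair $(n,H)$. Indeed, if $b$ lexicographically precedes $b'$, we could take $\alpha<\beta$ in $H$ above their splitting with $t^n_\alpha\subseteq b'$ and $t^n_\beta\subseteq b$, and then $\beta\prec_n\alpha$. So $T$ has at most $\aleph_1$ cofinal branches.
\end{proof}

To recover Theorem \ref{five}, identify $\aleph_1$ points of an uncountable linear order with $\omega_1$ and apply Theorem \ref{main}, taking $<_5$ isomorphic to $C$. By Proposition \ref{distinct}, the order contains $\omega_1$, $\omega_1^*$, an uncountable set of reals, or an uncountable suborder of $C$ or $C^*$. What remains are the minimality of $X$ under $\PFA$ \cite{B73}, \cite{B84} and that of $C$ under $\MA_{\aleph_1}$ \cite[Theorem 2.1.12]{T07}.

Theorem \ref{main} can also be read as a Ramsey theorem for stationary sets. Say that a coloring of pairs from $\omega_1$ is \emph{order determined} if there are finitely many linear orderings $\prec_i$ of $\omega_1$ such that the color of $\alpha<\beta$ depends only on $\{i:\alpha\prec_i\beta\}$.

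\begin{cor} ($\BPFA$)
Given an order determined coloring, every stationary set has a stationary subset whose pairs receive at most $16$ colors. The number $16$ is optimal.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to each $\prec_i$ in turn. On the resulting stationary set the color is determined by $<_2$, $<_3$, $<_4$, and $<_5$.

For optimality we show that these four orders realize all $16$ patterns on any stationary $S$. We use the following observation. Suppose that $Y_\gamma$ $(\gamma\in G)$ are uncountable subsets of an Aronszajn ordered subset of $\omega_1$, where $G\subseteq\omega_1$ is uncountable. After shrinking $G$ and the sets $Y_\gamma$ to uncountable subsets, we can arrange that:
\begin{itemize}
\item the sets $Y_\gamma$ lie in pairwise disjoint convex sets;
\item for a single rational $q$, each $Y_\gamma$ has uncountably many $\alpha$ with $r_\alpha<q$ and uncountably many with $r_\alpha>q$.
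\end{itemize}
To see this, note that removing $\gamma$ from the order leaves countably many convex components, and choose one which has uncountable intersection with $Y_\gamma$. The chosen components form an uncountable tree under reverse inclusion with no uncountable chain. By $\MA_{\aleph_1}$, uncountably many are pairwise disjoint. The second item follows from the pigeonhole principle.

Apply the observation to $<_5$ and the sets $S\cap[s{}^\frown\gamma]$ of Lemma \ref{ladder}(2). Then $<_5$ induces an Aronszajn ordering $\triangleleft$ of $G$. A second application, to $\triangleleft$ with every set equal to $G$, gives $\gamma,\gamma'\in G$ with any prescribed relations in $<_1$, $<_2$, and $\triangleleft$. These determine the relations in $<_3$, $<_4$, and $<_5$ between $Y_\gamma$ and $Y_{\gamma'}$. Points of these two sets can still be chosen with any prescribed relations in $<_1$ and $<_2$.
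\end{proof}

The lower bound in Theorem \ref{strength} was obtained from orderings which contain many copies of $\omega_1$. I do not know whether these are needed.

\begin{question}
Suppose that every Aronszajn ordering of $\omega_1$ has a canonical decomposition. Must $\aleph_2$ be inaccessible in $L$?
\end{question}

\end{document}
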